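\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\mm}{\mathfrak m}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Penrose inequality and mass rigidity for ALH manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
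We bound the mass of an asymptotically locally hyperbolic (ALH) manifold from below in terms of the area and mean curvature of its boundary, and we show that only Kottler metrics attain the bound. The result holds in dimensions $3\le n\le7$, for Ricci-flat or negative Einstein conformal infinity, under a topological condition on enclosing hypersurfaces. It strengthens the toroidal positive mass theorem and its rigidity, due to Huang and Jang. For minimal boundaries it gives the Penrose inequality, with the total area of a possibly disconnected horizon, for toroidal infinity in all these dimensions and for hyperbolic infinity in dimensions three and four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $3\le n\le 7$ and write $d=n-1$. Fix $k\in\{0,-1\}$ and a closed connected $d$-manifold $(N,h)$ with $\Ric_h=k(n-2)h$ and volume $|N|$. The \emph{Kottler metric} of mass $m$ is
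\[
g_m=\frac{\dd r^2}{r^2+k-2mr^{2-n}}+r^2h .
\]
Its scalar curvature is $-n(n-1)$. We call $([\rho,\infty)\times N,g_m)$ a \emph{Kottler exterior} if $\rho>0$ and the denominator is positive for $r>\rho$, with at most a simple zero at $\rho$. We study manifolds $(M,g)$ with nonempty compact boundary and one end asymptotic to $b:=g_0$. They are called \emph{asymptotically locally hyperbolic} (ALH), and they have a Wang--Chru\'sciel--Herzlich mass $m$; see Section~\ref{sec:mass}.

Suppose that $N$ is a flat torus, $M\cong[1,\infty)\times N$, $R_g\ge-n(n-1)$, and $\partial M$ has mean curvature $H\le n-1$. Chru\'sciel, Galloway, Nguyen and Paetz \cite{CGNP} proved $m\ge0$, assuming for $n=3$ that the mass aspect does not change sign. Huang and Jang \cite[Theorems 6 and 10]{HJ} showed that $m=0$ occurs only for the reference metric. These results characterize one member of the Kottler family. We prove an inequality that characterizes every Kottler exterior with $H\le n-1$, for $k=-1$ as well as $k=0$.

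\medskip
\noindent{\bf Sign convention.} Unit normals $\nu$ point toward infinity, and $H=\Div_\Sigma\nu$.
\medskip

For a closed, possibly disconnected hypersurface $\Sigma$ with $0\le H\le n-1$, define
\begin{equation}\label{eq:ql}
\mm(\Sigma)=\frac12\left[\frac1{|N|}\int_\Sigma\Big(1-\frac{H^2}{(n-1)^2}\Big)^{\frac{n-1}n}\right]^{\frac n{n-1}}+\frac k2\left(\frac{|\Sigma|}{|N|}\right)^{\frac{n-2}{n-1}} .
\end{equation}
This equals $m$ on the level sets of $r$ in $g_m$. For $n=3$ and constant $H$ it is a normalized Hawking mass.

Let $\sigma$ denote the Yamabe invariant, with $\sigma=4\pi\chi$ for surfaces. We call a closed connected hypersurface $\Sigma'$ \emph{essential} if
\[
\sigma(\Sigma')\le k(n-1)(n-2)|N|^{\frac2{n-1}} .
\]
The right side is the Yamabe constant of $(N,h)$. For $k=0$, the condition says that $\Sigma'$ has no metric of positive scalar curvature. Our topological hypothesis is:
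\begin{itemize}
\item[(Y)] Every smooth closed hypersurface in the interior of $M$ that separates $\partial M$ from infinity has an essential component.
\end{itemize}
Among the hypersurfaces of least area that enclose $\partial M$ there is an outermost one, the \emph{outermost minimal-area enclosure}. It is minimal away from $\partial M$. It equals $\partial M$ when $\partial M$ is strictly outer-minimizing, for instance when $\partial M$ is an outermost minimal hypersurface.

\begin{Theorem}\label{thm:main}
Let $3\le n\le7$, and let $(M,g)$ be an ALH manifold of mass $m$ that satisfies \textup{(Y)}. Suppose $R_g\ge-n(n-1)$ in $M$ and $H\le n-1$ on $\partial M$. Let $\Sigma$ be the outermost minimal-area enclosure of $\partial M$. Then
\[
m\ge\mm(\Sigma).
\]
Equality holds if and only if the part of $M$ outside $\Sigma$ is isometric to a Kottler exterior of mass $m$.
\end{Theorem}

The case $H_0=0$ of the next statement is the Penrose inequality.

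\begin{Theorem}\label{thm:penrose}
In the setting of Theorem~\ref{thm:main}, suppose $H\le H_0$ on $\partial M$ for a constant $H_0\in[0,n-1]$, and define $\rho$ by $|\Sigma|=|N|\rho^{n-1}$. Then
\begin{equation}\label{eq:penrose}
2m\ge\Big(1-\frac{H_0^2}{(n-1)^2}\Big)\rho^n+k\rho^{n-2}.
\end{equation}
Equality holds if and only if the part of $M$ outside $\Sigma$ is a Kottler exterior of mass $m$ whose boundary has mean curvature $H_0$. If equality holds and $H_0>0$, then $\Sigma=\partial M$.
\end{Theorem}

Minimizing over $\rho$ gives optimal bounds that do not involve the area. The first contains \cite[Theorem 10]{HJ} for toroidal infinity.

\begin{Corollary}\label{cor:pmt}
In the setting of Theorem~\ref{thm:penrose}, the following hold.
\begin{enumerate}
\item If $k=0$, then $m\ge0$, with equality only if $(M,g)\cong([\rho,\infty)\times N,b)$.
\item If $k=-1$ and $H_0<n-1$, then
\[
m\ge-\frac{\rho_*^{\,n-2}}n,\qquad\text{where}\quad\rho_*^2=\frac{n-2}n\Big(1-\frac{H_0^2}{(n-1)^2}\Big)^{-1}.
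\]
Equality holds only if $H_0>0$ and $(M,g)$ is a Kottler exterior with boundary radius $\rho_*$. In particular, $m>-1/(3\sqrt3)$ when $n=3$ and $H\le0$.
\end{enumerate}
\end{Corollary}

Hypothesis (Y) cannot be dropped (Example~\ref{ex:HM}). It holds in the following cases.

\begin{Proposition}\label{prop:Y}
Let $M$ be orientable, with a continuous map $M\to N$ that has nonzero degree on the cross-sections of the end. Then \textup{(Y)} holds if $N$ is flat, and also if $k=-1$ and $n\in\{3,4\}$. Condition \textup{(Y)} also holds whenever $N$ is a K3 surface and $M$ is spin.
\end{Proposition}

Such a map exists if $M$ comes from $[1,\infty)\times N$ by taking connected sums and removing interior domains. So there may be any number of additional horizons, and all of them count in $|\Sigma|$.

The Penrose inequality for $k\le0$ goes back to Gibbons \cite{Gi} and to Chru\'sciel and Simon \cite{CS}. Ge, Wang, Wu and Xia \cite{GWWX} conjectured it in all dimensions and proved it for a class of graphs. Lee and Neves \cite{LN} used inverse mean curvature flow to prove a version for $n=3$. Their theorem assumes that the mass aspect is nonpositive and that a horizon has the genus of $N$. It bounds the supremum of the mass aspect, rather than the mass, by the area of that one horizon. The Hawking mass along this flow need not converge to the mass \cite{Ne}. For toroidal infinity and $n=3$, Alaee, Hung and Khuri \cite{AHK} proved $m\ge0$ without a sign condition, with rigidity, and a Penrose-type inequality whose constant depends on the solution of a PDE. Galloway and Tsang \cite{GT} extended toroidal positivity to manifolds with further ends. The sharp inequality for $k\le0$ is still listed as a conjecture in \cite{HW,Gr}, even for $n=3$. For spherical infinity and $n=3$, a recent preprint \cite{OA} proves the Penrose inequality by a different method, which reduces it to the asymptotically flat case.

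Our results have three limitations. We do not treat $k=1$. The bound $n\le7$ comes from the regularity of almost minimizing boundaries. For hyperbolic $N$ and $n\ge5$, hypothesis (Y) on $[1,\infty)\times N$ contains Schoen's conjecture on the Yamabe invariant of $N$, so those cases remain conditional.

The proof maximizes $\mm$ over enclosing hypersurfaces. The exponents in \eqref{eq:ql} are chosen so that the first variation is governed by a Schr\"odinger operator that cannot be positive on an essential component. This lets us increase the area indefinitely without decreasing $\mm$ (Section~\ref{sec:deform}). The same exponents, through H\"older's inequality, bound $\mm$ by the mass on all sufficiently large competitors, whatever their shape (Section~\ref{sec:large}). Rigidity is proved in Section~\ref{sec:rigid}.

To our knowledge the functional \eqref{eq:ql} is new, but several ingredients are borrowed. We use the minimizing hulls of Huisken and Ilmanen \cite{HI}, the brane action as in \cite{ACG}, and the rearranged second variation of Schoen and Yau \cite{SY}, which Cai and Galloway \cite{CG} combined with the Yamabe invariant. The idea of replacing a flow by a family of variational problems comes from Bray's thesis \cite{Br}.

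\section{Preliminaries}

\subsection{ALH manifolds and the mass}\label{sec:mass}
We follow the conventions of \cite{HJ}. A smooth, connected, complete manifold $(M,g)$ with nonempty compact boundary is \emph{ALH} if the complement of a compact set is identified with $(r_0,\infty)\times N$ so that
\[
e:=g-b\in C^{2,\alpha}_{-q}\ \text{ for some }q\in(\tfrac n2,n),\qquad r(R_g+nd)\in L^1 .
\]
Here $C^{2,\alpha}_{-q}$ is the H\"older space of $b$ with decay $r^{-q}$. Write $S_s=\{r=s\}$, and let $B_s$ be the compact part of $M$ inside $S_s$. With $V=\sqrt{r^2+k}$ and all operations taken in $b$, the mass \cite{Wa,CH} is
\[
m=\frac1{2d|N|}\lim_{s\to\infty}\int_{S_s}\Big(V(\Div e-\dd\tr e)(\nu)+(\tr e)\,\nu(V)-e(\nabla V,\nu)\Big).
\]
We use two known facts.
\begin{itemize}
\item[(F1)] For $0<q'<n$, the operator $\Delta_g-n$ with Dirichlet condition on $\partial M$ is an isomorphism $C^{2,\alpha}_{-q'}\to C^{0,\alpha}_{-q'}$ \cite[Lemma 2.7]{HJ}.
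\item[(F2)] The divergence of the mass integrand is $V(R_g+nd)$ plus $V$ times terms quadratic in $e,\nabla e,\nabla^2e$ \cite{CH}. So the masses converge if $g_j\to g$ in $C^2_{-q'}$ for some $q'>n/2$ and the functions $r|R_{g_j}+nd|$ have a common integrable bound.
\end{itemize}

The next lemma is a density theorem of the usual kind; compare \cite{DS}.

\begin{lemma}\label{lem:density}
Suppose $R_g\ge-nd$, and fix $s$. There are ALH metrics $g^\eps$ with scalar curvature at least $-nd$ such that:
\begin{enumerate}
\item as $\eps\to0$, $|g^\eps-g|_g\to0$ uniformly, and the mass of $g^\eps$ tends to that of $g$;
\item $g^\eps=(1+\eps)^{4/(n-2)}g$ on $B_s$;
\item near infinity $g^\eps=e^{2\phi}b$, where
\begin{equation}\label{eq:exp}
\phi=\frac{\mu}{n+1}r^{-n}+O(r^{-n-2}),\qquad r\partial_r\phi=-\frac{n\mu}{n+1}r^{-n}+O(r^{-n-2}),
\end{equation}
and $\mu\in C^\infty(N)$ has mean value equal to the mass of $g^\eps$.
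\end{enumerate}
\end{lemma}

\begin{proof}
Put $a_n=4d/(n-2)$. For $u=1+v>0$, the scalar curvature $\tilde R$ of $u^{4/(n-2)}g$ satisfies
\begin{equation}\label{eq:conf}
u^{\frac{n+2}{n-2}}(\tilde R+nd)=-a_n(\Delta_g-n)v+(R_g+nd)u+\mathcal Q(v),
\end{equation}
where $\mathcal Q(v)=nd\big(u^{\frac{n+2}{n-2}}-1-\frac{n+2}{n-2}v\big)$ is nonnegative and $O(v^2)$.

Let $w_0>0$ be the decaying solution of $\Delta_gw_0=nw_0$ with $w_0=1$ on $\partial M$. Choose a smooth, concave, nondecreasing function $\theta$ that is linear near $0$, vanishes at $0$, and equals $1$ on $w_0(B_{2s})$. Then $w=\theta(w_0)$ equals $1$ on $B_{2s}$, and $(\Delta_g-n)w$ is nonpositive with compact support. By \eqref{eq:conf}, the metric $g'=(1+\eps w)^{4/(n-2)}g$ has $R_{g'}\ge-nd$, strictly on $B_{2s}$. By (F2), its mass tends to that of $g$ as $\eps\to0$.

Now fix $\eps$ and $q'\in(n/2,q)$. Let $\chi_\lambda=\chi(r/\lambda)$ be a cutoff equal to $1$ on $B_\lambda$ and $0$ outside $B_{2\lambda}$. Put
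\[
g_\lambda=\chi_\lambda g'+(1-\chi_\lambda)b,\qquad F_\lambda=R_{g_\lambda}+nd-\chi_\lambda(R_{g'}+nd).
\]
As $\lambda\to\infty$, $g_\lambda\to g'$ in $C^{2,\alpha}_{-q'}$ and $F_\lambda\to0$ in $C^{0,\alpha}_{-q'}$. Also $F_\lambda$ is supported in $\{\lambda\le r\le2\lambda\}$. By (F1) we can solve $a_n(\Delta_{g_\lambda}-n)v=F_\lambda(1+v)$ with $v\to0$ in $C^{2,\alpha}_{-q'}$. The right side of \eqref{eq:conf}, for $g_\lambda$, becomes $\chi_\lambda(R_{g'}+nd)u+\mathcal Q(v)\ge0$. Since $R_{g'}>-nd$ on $B_{2s}$, for large $\lambda$ we can cut $v$ off inside $B_{2s}$, so that it vanishes on $B_s$, and keep this sign. Let $g^\eps=(1+v)^{4/(n-2)}g_\lambda$ with $\lambda$ large. Then (2) holds, and (1) follows from (F2).

For $r>2\lambda$ we have
\[
(r^2+k)v_{rr}+(nr+dk/r)v_r+r^{-2}\Delta_hv=nv .
\]
Expand $v$ in eigenfunctions of $\Delta_h$. Beyond a fixed radius, $r^{-n}-r^{-n-1}$ is a supersolution for every mode. Thus $v$ and all its derivatives along $N$ are $O(r^{-n})$. By Schauder estimates, so are their $r\partial_r$-derivatives. Hence $r^2v_{rr}+nrv_r-nv=O(r^{-n-2})$, with all derivatives along $N$. The homogeneous solutions are $r$ and $r^{-n}$, so integration gives \eqref{eq:exp}. Finally, the mass integrand of $e^{2\phi}b$ is $2d\mu\,r^{-d}+o(r^{-d})$.
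\end{proof}

\subsection{Admissible regions}\label{sec:adm}
From now on, $H\le d$ on $\partial M$. This subsection and Section~\ref{sec:deform} apply also to the metrics $(1+\eps)^2g$ with $\eps\ge0$.

Attach a collar $\Gamma$ to the other side of $\partial M$ and extend $g$ smoothly over it. A \emph{region} is a set $E\supset\Gamma$ of finite perimeter with $E\cap M$ bounded. Its perimeter $P(E)$ includes any part of $\partial E$ that lies on $\partial M$. We often use
\begin{equation}\label{eq:sub}
P(E\cup F)+P(E\cap F)\le P(E)+P(F).
\end{equation}

\begin{definition}
A region $\Omega$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $P(\Omega)\le P(E)$ for every region $E\supset\Omega$;
\item[(A2)] $P(\Omega)\le P(E)+d\Vol(\Omega\setminus E)$ for every region $E\subset\Omega$;
\item[(A3)] every component of $\Omega$ meets $\Gamma$.
\end{itemize}
\end{definition}

The hypersurfaces $S_s$ are strictly mean convex for large $s$. So, for any region $E$, the perimeter has minimizers among regions containing $E$, and they lie in a fixed bounded set. By \eqref{eq:sub} there is a largest one, the \emph{hull} $E^*$. The outermost minimal-area enclosure of $\partial M$ is $\partial\Gamma^*$. If $|H|\le d$ on $\partial E$, write
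\[
c=1-\frac{H^2}{d^2},\qquad f(H)=c^{d/n},\qquad Q(E)=\int_{\partial E}f(H),\qquad D(E)=P(E)-Q(E).
\]
Then $\mm(E):=\mm(\partial E)=\frac12(Q/|N|)^{n/d}+\frac k2(P/|N|)^{(n-2)/d}$.

\begin{lemma}\label{lem:adm}
\begin{enumerate}
\item The boundary of an admissible region is a closed embedded hypersurface of class $W^{2,p}$ for all $p<\infty$, with $0\le H\le d$ almost everywhere.
\item A sequence of admissible regions with bounded perimeter has a subsequence whose boundaries converge, as $C^1$ graphs, to the boundary of an admissible region. Along it, $P$ and $\Vol$ converge, $H$ converges weakly, and $Q$ is upper semicontinuous. The same holds if the regions are admissible for $(1+\eps_j)^2g$ with $\eps_j\to0$.
\item If a region $E$ satisfies \textup{(A2)} and \textup{(A3)} and has $W^{2,p}$ boundary with $p>d$, then $E^*$ is admissible. On $\partial E^*\setminus\partial E$ we have $H=0$, and on $\partial E^*\cap\partial E$ the two mean curvatures agree almost everywhere. In particular, $D(E^*)\le D(E)$ if $|H|\le d$ on $\partial E$.
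\end{enumerate}
\end{lemma}

\begin{proof}
(1) For every region $F$, (A1), (A2) and \eqref{eq:sub} give $P(\Omega)\le P(F)+d\Vol(\Omega\setminus F)$. A local competitor $F$ need not contain $\Gamma$. However, \eqref{eq:sub} and the divergence theorem, applied to an extension of the normal of $\partial M$, give $P(F\cup\Gamma)\le P(F)+C\Vol(\Gamma\setminus F)$. So $\Omega$ minimizes perimeter locally, up to a fixed multiple of the volume change. For $n\le7$ such sets have $C^{1,\alpha}$ boundary and uniform density bounds, and their $L^1$ convergence implies $C^1$ graphical convergence \cite{Ta}, \cite[Part III]{Ma}. The mean curvature is bounded, so the boundary is $W^{2,p}$. Condition (A1) gives $H\ge0$. Condition (A2) gives $H\le d$ off $\partial M$. On $\partial\Omega\cap\partial M$ the two mean curvatures agree almost everywhere.

(2) Suppose $P(\Omega)\le a$. For $s\ge s_0(a)$ we cannot have $S_s\subset\Omega$, since $\partial\Omega\setminus B_s$ would then project onto $N$ and have area at least $s^d/C$. If $\Omega$ meets $S_{s_1}$, then (A3) shows that $\partial\Omega$ meets $S_s$ for all $s\in(s_0,s_1)$. The density bound gives $\log(s_1/s_0)\le C(1+a)$. So the regions lie in a fixed bounded set, and the compactness quoted above applies. Conditions (A1) and (A2) pass to the limit by \eqref{eq:sub} and lower semicontinuity, and (A3) passes by $C^1$ convergence. The mean curvatures converge weakly, and $f$ is concave, so $Q$ is upper semicontinuous.

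(3) The hull satisfies (A1). For a region $F\subset E^*$,
\[
P(F)\ge P(F\cup E)+P(F\cap E)-P(E)\ge P(E^*)-d\Vol(E\setminus F),
\]
which gives (A2). A component of $E^*$ that misses $E$ could be deleted, which gives (A3). The hull is locally minimizing away from $E$. Finally, two $W^{2,p}$ functions have the same derivatives almost everywhere on the set where they agree.
\end{proof}

Thus $\Gamma^*$ is admissible. If $\Omega$ is admissible, then $P(\Omega^*)=P(\Omega)$ and $\mm(\Omega^*)\ge\mm(\Omega)$. Pushing $\partial\Omega$ slightly outward and smoothing it shows that, under (Y), $\partial\Omega$ has an essential component.

\subsection{The topological condition}

\begin{proof}[Proof of Proposition~\ref{prop:Y}]
A separating hypersurface has a union of components that is cobordant in $M$ to a cross-section of the end. In the first two cases, some component $\Sigma'$ therefore maps to $N$ with nonzero degree.

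If $N$ is flat, a finite cover of $\Sigma'$ maps with nonzero degree to a torus of dimension at most $6$. So $\Sigma'$ has no metric of positive scalar curvature \cite{SY}.

If $k=-1$ and $n=3$, Kneser's theorem gives $\chi(\Sigma')\le\chi(N)$. If $k=-1$ and $n=4$, then $N$ is hyperbolic. The total volume $v$ of the hyperbolic pieces of $\Sigma'$ is proportional to its simplicial volume \cite{Gro,So}, so $v\ge|N|$. By Perelman's work, $\sigma(\Sigma')=-6v^{2/3}$ \cite[Section 93]{KL}.

In the K3 case, some component is spin with nonzero $\hat A$-genus, and Lichnerowicz's theorem applies.
\end{proof}

\begin{example}\label{ex:HM}
The Horowitz--Myers soliton \cite{HM} is complete, with toroidal infinity, scalar curvature $-nd$ and negative mass. Let $G>0$ be a Green's function of $n-\Delta$ on it. By \eqref{eq:conf}, the metric $(1+\eps G)^{4/(n-2)}g$ has scalar curvature at least $-nd$. Its mass is negative for small $\eps$, and very small spheres about the pole have $H<0$. Removing a small ball shows that Theorem~\ref{thm:main} fails without (Y).
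\end{example}

\section{Deform a hypersurface and increase its quasi-local mass}\label{sec:deform}

In this section $R_g\ge-nd$. Let $\Omega$ be admissible with boundary $\Sigma$. If $k=-1$, assume also that $Q(\Omega)>0$. Put
\[
\beta=-k\,\frac{n-2}n|N|^{2/d}(PQ)^{-1/d},\qquad U=\frac{nd}2\beta c^{1/n},\qquad\kappa=-k\frac{d(d-1)}2|N|^{2/d},
\]
where $\beta=0$ if $k=0$. The function $\mm$ is convex in $(Q,P)$, and $\partial_P\mm=-\beta\,\partial_Q\mm$. So any change of region that increases $Q-\beta P$, with $\beta$ held fixed, increases $\mm$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:U}
\|U\|_{L^{d/2}(\Sigma)}=\kappa\,(PQ)^{-1/d}\Big(\int_\Sigma c^{\frac d{2n}}\Big)^{2/d}\le\kappa .
\end{equation}

Let $A$ be the second fundamental form, and let $L=-\Delta_\Sigma-|A|^2-\Ric(\nu,\nu)$ be the Jacobi operator. Define $R_\Sigma$ by the Gauss equation; it lies in every $L^p$. Then
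\[
\LL:=L-\frac{nd}2c+U=-\Delta_\Sigma+\frac12R_\Sigma+U-\frac12W,\qquad W:=R_g+nd+|\mathring A|^2\ge0 .
\]
Let $\psi=-f'(H)=\frac{2H}{nd}c^{-1/n}$, with values in $[0,\infty]$. Where $c>0$ we have $Hf(H)=\frac{nd}2c\psi$ and $\beta H=U\psi$. Hence
\begin{equation}\label{eq:key}
-\psi L\varphi+(f(H)-\beta)H\varphi=-\psi\LL\varphi .
\end{equation}
Formally, the left side is the integrand of the first variation of $Q-\beta P$ with normal speed $\varphi$.

\begin{lemma}\label{lem:spec}
Let $\Sigma'$ be an essential component of $\Sigma$. If $\LL\ge0$ on $\Sigma'$, then $W=0$ and $R_\Sigma=-2U$ almost everywhere on $\Sigma'$, and $\|U\|_{L^{d/2}(\Sigma')}=\kappa$.
\end{lemma}

\begin{proof}
Approximate $\Sigma'$ in $W^{2,p}$ by smooth hypersurfaces, with $p$ large. The metrics converge uniformly, and the scalar curvatures converge in $L^{p/2}$. If $d=2$, the Gauss--Bonnet theorem passes to the limit and gives
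\[
0\le\langle\LL1,1\rangle\le-\kappa+\int_{\Sigma'}U-\frac12\int_{\Sigma'}W .
\]
If $d\ge3$, put $a=4(d-1)/(d-2)>2$. Almost minimizers of the Yamabe quotients of the approximations are bounded in $W^{1,2}$. They give functions $u_j\ge0$ on $\Sigma'$ with
\[
\|u_j\|_{L^{2d/(d-2)}}=1,\qquad\int a|\nabla u_j|^2+R_\Sigma u_j^2\le-2\kappa+o(1).
\]
By H\"older's inequality,
\[
0\le2\langle\LL u_j,u_j\rangle\le-2\kappa+2\|U\|_{L^{d/2}(\Sigma')}-\int\big((a-2)|\nabla u_j|^2+Wu_j^2\big)+o(1).
\]
By \eqref{eq:U}, the $u_j$ converge in $W^{1,2}$ to a positive constant. In both cases we obtain $W=0$, $\|U\|_{L^{d/2}(\Sigma')}=\kappa$ and $\langle\LL1,1\rangle=0$. Since $\LL\ge0$, it follows that $\LL1=0$.
\end{proof}

The next lemma realizes \eqref{eq:key} within the admissible class. It needs care because $\nu$ is only $W^{1,p}$ and the bound $H\le d$ must be kept pointwise. We say that a region arises from $\Omega$ by \emph{moving $\Sigma'$} if its boundary consists of $\Sigma\setminus\Sigma'$ and a $C^1$-small graph over $\Sigma'$.

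\begin{lemma}\label{lem:deform}
Suppose $\Omega=\Omega^*$. Let $\varphi>0$ be a function on a component $\Sigma'$ of $\Sigma$ that lies in every $W^{2,p}$. Assume that $\LL\varphi$ is bounded and that $\LL\varphi\le-\delta$ on $\{H>d-\delta\}$ for some $\delta>0$. Let $\gamma\ge0$, and suppose
\[
\int_{\Sigma'}(\gamma\varphi-\psi\LL\varphi)>0,
\]
where the value $+\infty$ is allowed. Then there are admissible regions $\Omega_t\supset\Omega$, obtained by moving $\Sigma'$ and converging to $\Omega$ as $t\downarrow0$, at which $Q-\beta P+\gamma\Vol$ is strictly larger than at $\Omega$.
\end{lemma}

\begin{proof}
The function $\zeta=L\varphi$ is bounded. After decreasing $\delta$, we have $\zeta\le-\delta$ on $\{H>d-\delta\}$. Fix $p>d$, and parametrize $\Sigma'$ as a graph over a smooth hypersurface.

\emph{Step 1: approximating the normal variation.} Mean curvature is a smooth map from $W^{2,p}$ embeddings to $L^p$. Its derivative in the direction of a vector field $Y$ along $\Sigma'$ is
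\[
DH(Y)=-\langle\Delta_\Sigma Y,\nu\rangle-2\langle A,\nabla Y\rangle-\Ric(Y,\nu).
\]
Mollify $\nu$ at scale $\eps$ and normalize it to a unit field $\nu_\eps$. Since $\nu\in W^{1,s}$ for every $s<\infty$, we have
\[
\nu_\eps\to\nu\text{ in }W^{1,s},\qquad\|\nu_\eps-\nu\|_{L^s}=O(\eps),\qquad\|\nu_\eps\|_{W^{2,s}}=o(\eps^{-1}).
\]
Therefore
\[
\langle\Delta_\Sigma\nu_\eps,\nu\rangle=\langle\Delta_\Sigma\nu_\eps,\nu-\nu_\eps\rangle-|\nabla\nu_\eps|^2\longrightarrow-|A|^2\quad\text{in }L^p .
\]
It follows that $DH(\varphi\nu_\eps)\to\zeta$ and $\Div_\Sigma(\varphi\nu_\eps)\to H\varphi$ in $L^p$.

\emph{Step 2: prescribing the mean curvature.} Fix a smooth field $T$ with $\langle T,\nu\rangle>0$. The operator $Jv=DH(vT)$ has principal part $-\langle T,\nu\rangle\Delta_\Sigma$, and its lower-order coefficients lie in every $L^s$. So $J+\Lambda:W^{2,p}\to L^p$ is invertible for some large constant $\Lambda$. For fixed $\eps$, the implicit function theorem gives a smooth curve $v(t)$ in $W^{2,p}$, with $v(0)=0$, such that the embedding $F_t=\exp(t\varphi\nu_\eps+v(t)T)$ has mean curvature
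\[
H_t=H+t\zeta-\Lambda v(t).
\]
Moreover $v'(0)=(J+\Lambda)^{-1}(\zeta-DH(\varphi\nu_\eps))$ tends to $0$ in $W^{2,p}\subset C^1$ as $\eps\to0$. Let $Y=\varphi\nu_\eps+v'(0)T$. For small $\eps$ and then small $t>0$, the hypersurfaces $F_t(\Sigma')$ foliate an outer collar of $\Sigma'$. They satisfy $-Ct\le H_t\le d$, and $H_t\le H-t\delta/2$ on $\{H>d-\delta\}$. Let $E_t$ be the union of $\Omega$ with this collar up to time $t$.

The quotients $(f(H_t)-f(H))/t$ are bounded below. So Fatou's lemma shows that the lower right derivative of $(Q-\beta P+\gamma\Vol)(E_t)$ at $t=0$ is at least
\[
\int_{\Sigma'}-\psi\,\big(\zeta-\Lambda v'(0)\big)+(f(H)-\beta)\Div_\Sigma Y+\gamma\langle Y,\nu\rangle .
\]
By Fatou's lemma again and \eqref{eq:key}, this is positive for small $\eps$. Fix such an $\eps$.

\emph{Step 3: passing to the hull.} The unit normal of the foliation is a continuous $W^{1,p}$ field with divergence $H_t\le d$. For a region $F\subset E_t$, the divergence theorem gives
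\[
P(E_t)\le P(F\cup\Omega)+d\Vol\big(E_t\setminus(F\cup\Omega)\big).
\]
Together with \eqref{eq:sub} and (A2) for $\Omega$, this proves (A2) for $E_t$. So $\Omega_t=E_t^*$ is admissible. Any limit of the $\Omega_t$ contains $\Omega$ and has perimeter at most $P(\Omega)$. Since $\Omega=\Omega^*$, we get $\partial\Omega_t\to\Sigma$ in $C^1$. No component other than $\Sigma'$ moves, since moving it back would strictly decrease the perimeter.

We claim that $P(\Omega_t)=P(E_t)+o(t)$. Extend $F_t$ to a $C^1$ family of ambient $C^1$ diffeomorphisms $\Phi_t$ with $\Phi_t(\Omega)=E_t$, and extend $Y$ by its initial velocity. The regions $G_t=\Phi_t^{-1}(\Omega_t)$ contain $\Omega$, and $\partial G_t\to\Sigma$ in $C^1$. By (A1),
\[
P(\Omega_t)=P(G_t)+t\int_{\partial G_t}\Div_{\partial G_t}Y+o(t)\ge P(\Omega)+t\int_\Sigma\Div_\Sigma Y+o(t)=P(E_t)+o(t).
\]
Since $P(\Omega_t)\le P(E_t)$, the claim follows. Also $D(\Omega_t)\le D(E_t)$ and $\Omega_t\supset E_t$. Hence $Q-\beta P+\gamma\Vol$ loses at most $o(t)$ in passing from $E_t$ to $\Omega_t$.
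\end{proof}

\begin{proposition}\label{prop:grow}
Assume \textup{(Y)}. Let $\Omega_0$ be admissible and $a>P(\Omega_0)$. There is an admissible region $\Omega=\Omega^*$ containing $\Omega_0$ with
\[
P(\Omega)=a,\qquad\mm(\Omega)\ge\mm(\Omega_0).
\]
If $\Omega_0=\Omega_0^*$, $\Sigma'$ is an essential component of $\partial\Omega_0$, and $a$ is close to $P(\Omega_0)$, then $\Omega$ can be obtained by moving $\Sigma'$.
\end{proposition}

\begin{proof}
Suppose first that $R_g>-nd$ and $Q(\Omega_0)>0$. For small $\gamma>0$, maximize $\mm+\gamma\Vol$ over admissible $\Omega\supset\Omega_0$ with $P(\Omega)\le a$. A maximizer $\Omega$ exists by Lemma~\ref{lem:adm}, and the volume term forces $\Omega=\Omega^*$. Since $P(\Omega)\ge P(\Omega_0)$ and $k\le0$, we have $Q(\Omega)^{n/d}\ge Q(\Omega_0)^{n/d}-C\gamma>0$.

Suppose $P(\Omega)<a$. Because $W>0$, Lemma~\ref{lem:spec} shows that the first eigenvalue of $\LL$ on an essential component is negative. Apply Lemma~\ref{lem:deform} to its positive eigenfunction, with $\gamma/\partial_Q\mm$ in place of $\gamma$. By convexity of $\mm$, this contradicts maximality. So $P(\Omega)=a$. Now let $\gamma\to0$ and take the hull of a limit.

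In general, use the metric $(1+\eps)^2g$, with $a$ scaled accordingly. Its scalar curvature exceeds $-nd$, and $\Omega_0$ remains admissible and has $H<d$. Then let $\eps\to0$, using Lemma~\ref{lem:adm}, and take the hull.

For the last statement, compactness and $\Omega_0=\Omega_0^*$ show that all competitors have boundaries $C^1$-close to $\partial\Omega_0$ when $a-P(\Omega_0)$ and $\eps$ are small. Maximize only over those obtained by moving $\Sigma'$. This class is closed under limits, under hulls (as in Step 3 above), and under the deformations of Lemma~\ref{lem:deform}. The moved component is diffeomorphic to $\Sigma'$, hence essential. So the same proof applies.
\end{proof}

\section{Large regions and the mass inequality}\label{sec:large}

The estimate in this section rests on the Minkowski formula for a conformal Killing field. It does not assume that the hypersurfaces are graphs, or even that they leave every compact set.

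\begin{proposition}\label{prop:large}
Suppose $g=e^{2\phi}b$ near infinity, with $\phi$ as in \eqref{eq:exp}, and let $m$ be the mean value of $\mu$. If $\Omega_j$ are admissible and $P(\Omega_j)\to\infty$, then $\limsup\mm(\Omega_j)\le m$.
\end{proposition}

\begin{proof}
We omit the index $j$, and we divide all measures on hypersurfaces and on $N$ by $|N|$. Thus $P=\rho^d$ with $\rho\to\infty$, and $2\mm=Q^{n/d}+k\rho^{d-1}$. Constants $C$ are independent of $\Omega$. Radii $s$ are large, and are chosen so that $\Sigma=\partial\Omega$ meets $S_s$ in a null set. Put
\[
\Sigma_s^+=\Sigma\cap\{r>s\},\qquad N_s=\{y\in N:(s,y)\in\Omega\},\qquad\omega(s)=|N_s|\in[0,1].
\]

\emph{Step 1: three inequalities.} The field $X=rV\partial_r$ is conformal Killing for $b$, hence for $g$. Its length is $\bar r=e^\phi r$, and its divergence along any hypersurface is $d\bar rw$, where
\[
w=\eta e^{-\phi}(1+r\partial_r\phi),\qquad\eta=V/r .
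\]
By \eqref{eq:exp},
\begin{equation}\label{eq:w}
w-\eta=O(r^{-n}),\qquad1-w^2=-k\bar r^{-2}+2\mu\bar r^{-n}+O(r^{-n-2}).
\end{equation}
On $\Sigma$, put $z=\langle X,\nu\rangle/\bar r$ and $\tau=1-\max(z,0)^2$. Then $1-z^2\le\tau$ and $1-z\le2\tau$.

Comparing $\Omega$ with $\Omega\cup B_s$ in (A1) gives
\begin{equation}\label{eq:low}
|\Sigma\setminus\Sigma_s^+|\le(1+Cs^{-n})\,s^d\,(1-\omega(s)).
\end{equation}
For a smooth function $\xi$ on $N$, the field $\xi\bar r^{-n}X$ is divergence free. So $\int_{\Sigma_s^+}\xi\bar r^{-d}z=\int_{N_s}\xi$, and therefore
\begin{equation}\label{eq:flux}
\int_{\Sigma_s^+}\xi\bar r^{-d}\le\int_{N_s}\xi+2\sup|\xi|\int_{\Sigma_s^+}\bar r^{-d}\tau .
\end{equation}

Let $\chi(r)\ge0$ be Lipschitz and vanish for small $r$. The first variation formula for $\chi\eta X$ reads
\[
\int_\Sigma\chi\eta\bar rzH=\int_\Sigma d\chi\eta\bar rw+X(\chi\eta)(1-z^2).
\]
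We also have $c\le1+\eta^2(1-\tau)-2\eta zH/d$. For $z\ge0$ this says $(H/d-\eta z)^2\ge0$, and for $z<0$ it follows from $H\ge0$. Multiply by $\chi\bar r$ and integrate. Since $X(\eta)\ge0$, we obtain
\[
\int_\Sigma\chi\bar r(c+\eta^2\tau)+\frac2d\,\eta X(\chi)(1-z^2)\le\int_\Sigma\chi\bar r\big(1-w^2+(w-\eta)^2\big).
\]
We may let $\chi$ jump up from $0$ at $r=s$, because the jump adds a nonnegative term to the left side. If $r\chi'\ge-\chi/2$ for $r>s$, then \eqref{eq:w} gives
\begin{equation}\label{eq:mink}
\int_{\Sigma_s^+}\chi\bar r\Big(c+\frac\tau4\Big)\le\int_{\Sigma_s^+}\chi\Big(-\frac k{\bar r}+(2\mu+Cr^{-2})\bar r^{-d}\Big).
\end{equation}

\emph{Step 2: the case $k=-1$.} Fix $\delta>0$ and put
\[
\ell^n=\rho^{d-1}+2m+\delta,\qquad r_1=\sqrt{\ell\rho},\qquad B=\frac{\ell^n+\rho^{d-1}}d .
\]
Then $1\ll\ell\ll r_1\ll\rho$ and $B\sim2\ell^n/d$. It suffices to prove $Q\le\ell^d$ for large $\rho$. Choose $s\in[\ell/3,\ell/2]$ and $\chi=\max\{1,(r_1/r)^{1/2}\}$. For $r>s$ we have
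\begin{align*}
\frac nd\,\ell\,c^{d/n}&\le\chi\bar rc+\frac{\ell^n}d\bar r^{-d},\\
\chi\Big(\frac1{\bar r}+(2\mu+Cr^{-2})\bar r^{-d}\Big)&\le\frac{d-1}{d\rho}+\Big(\frac{\rho^{d-1}}d+2\mu+\delta\Big)\bar r^{-d}.
\end{align*}
The first inequality is Young's inequality. So is the second when $r\ge r_1$. When $r\le r_1$, its left side is at most $Cr_1^{d-1}\bar r^{-d}$, and $r_1\ll\rho$. Combining these with \eqref{eq:mink} and \eqref{eq:flux} yields
\[
\frac nd\,\ell\int_{\Sigma_s^+}c^{d/n}\le\frac{d-1}d\rho^{d-1}+B+2m+\delta-(B-C)(1-\omega(s))+\int_{\Sigma_s^+}\Big(CB-\frac{\chi\bar r^n}4\Big)\bar r^{-d}\tau .
\]
The last integral is nonpositive, because $\chi r^n\ge(r_1/s)^{1/2}s^n\gg B$. By \eqref{eq:low} and $n2^{-d}<1$,
\[
\frac nd\,\ell\,|\Sigma\setminus\Sigma_s^+|\le(B-C)(1-\omega(s)).
\]
Adding the last two inequalities gives $\frac nd\ell Q\le\frac{d-1}d\rho^{d-1}+B+2m+\delta=\frac nd\ell^n$, as required.

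\emph{Step 3: the case $k=0$.} Take $\chi=1$. From \eqref{eq:mink} and \eqref{eq:flux},
\begin{equation}\label{eq:k0}
\int_{\Sigma_s^+}\bar r\Big(c+\frac\tau8\Big)\le\int_{N_s}(2\mu+Cs^{-2})\le C\omega(s),\qquad\int_{\Sigma_s^+}\bar r^{-d}\le(1+Cs^{-n})\,\omega(s).
\end{equation}
The second inequality and the flux identity imply
\begin{equation}\label{eq:mono}
\omega(s')\le(1+Cs^{-n})\,\omega(s)\qquad\text{for }s'>s .
\end{equation}
The part of $\Sigma$ in $\{s<r<2s\}$ has area at most $Cs^d\omega(s)$, and the integral of $1-z^2$ over it is at most $C\omega(s)/s$. By the coarea formula and the Cauchy--Schwarz inequality, there is $s'\in(s,2s)$ for which $N_{s'}$ has perimeter at most $Cs^{-(d-1)/2}\omega(s)$ in $(N,h)$. The isoperimetric inequality on $N$ gives
\[
\min\{\omega(s'),1-\omega(s')\}\le Cs^{-1/2}\omega(s).
\]
Suppose the minimum is $\omega(s')$. Then $\omega(2s)\le2^{-n}\omega(s)$. By \eqref{eq:mono}, $\omega<1/2$ from then on, so the same alternative holds at $2s,4s,\dots$. Summing the areas of the shells and using \eqref{eq:low} gives $P\le Cs^d$.

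Since $P\to\infty$, this is eventually false for each fixed $s$. So we have $1-\omega(s')\le Cs^{-1/2}$ instead. Apply this at arbitrarily large radii and use \eqref{eq:mono}. For each fixed $s$ we get
\[
\limsup_{j\to\infty}\,(1-\omega(s))\le Cs^{-n}.
\]
Now \eqref{eq:k0} gives $0\le\limsup\int_{\Sigma_s^+}\bar rc\le2m+Cs^{-2}$, so $m\ge0$. By \eqref{eq:low} and H\"older's inequality,
\[
Q\le Cs^d(1-\omega(s))+\Big(\int_{\Sigma_s^+}\bar rc\Big)^{d/n}\Big(\int_{\Sigma_s^+}\bar r^{-d}\Big)^{1/n}.
\]
Letting $j\to\infty$ and then $s\to\infty$ gives $\limsup Q\le(2m)^{d/n}$.
\end{proof}

\begin{proposition}\label{prop:ineq}
Under the hypotheses of Theorem~\ref{thm:main}, every admissible region $\Omega$ satisfies $\mm(\Omega)\le m$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:density} with $\Omega\cap M\subset B_{s/2}$. On $B_s$, the metric $g^\eps$ is a constant multiple of $g$ with factor greater than $1$. So $\Omega$ still satisfies (A2), and $\partial M$ still has $H\le d$. The $g^\eps$-hull $\Omega^\eps$ of $\Omega$ is therefore admissible for $g^\eps$.

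By (A1) and the uniform convergence of the metrics, $P_{g^\eps}(\Omega^\eps)\to P_g(\Omega)$. Also $D_{g^\eps}(\Omega^\eps)\le D_{g^\eps}(\Omega)\to D_g(\Omega)$. Hence $\liminf\mm_{g^\eps}(\Omega^\eps)\ge\mm_g(\Omega)$. Propositions~\ref{prop:grow} and~\ref{prop:large} show that $\mm_{g^\eps}(\Omega^\eps)$ is at most the mass of $g^\eps$. Let $\eps\to0$.
\end{proof}

Taking $\Omega=\Gamma^*$ proves the inequality in Theorem~\ref{thm:main}.

\section{Rigidity and the Penrose inequality}\label{sec:rigid}

We keep the hypotheses of Theorem~\ref{thm:main}. Call an admissible region $\Omega$ \emph{extremal} if $\Omega=\Omega^*$ and $\mm(\Omega)=m$. By Proposition~\ref{prop:ineq}, the regions that Proposition~\ref{prop:grow} produces from an extremal region are again extremal. If $k=-1$ they have $Q>0$, since $P$ increases while $\mm$ stays fixed.

\begin{proposition}\label{prop:rigid}
Let $\Omega$ be extremal, with $Q(\Omega)>0$ if $k=-1$. Suppose $\partial\Omega$ has an essential component $\Sigma'$ that is not minimal. Then $\partial\Omega=\Sigma'$, and the part of $M$ outside $\Sigma'$ is a Kottler exterior of mass $m$.
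\end{proposition}

\begin{proof}
\emph{Step 1: the geometry of $\Sigma'$.} If $\LL$ had a negative first eigenvalue on $\Sigma'$, Lemma~\ref{lem:deform} with $\gamma=0$ would increase $\mm$, because $\psi\not\equiv0$. This contradicts Proposition~\ref{prop:ineq}. So Lemma~\ref{lem:spec} gives $W=0$ and $\LL=-\Delta_\Sigma$ on $\Sigma'$.

Suppose $H$ is not constant on $\Sigma'$. Choose $H_1<d$ so that $\{H>H_1\}$ has neither zero nor full measure, and let $\xi$ be its characteristic function minus its mean value. Solve $\Delta_\Sigma\varphi=\xi$, and add a constant so that $\varphi>0$. Then $\LL\varphi=-\xi$ is a negative constant on $\{H>H_1\}$. Since $\psi$ is strictly increasing in $H$, we have $\int\psi\xi>0$. Lemma~\ref{lem:deform} again gives a contradiction.

So $\Sigma'$ has constant mean curvature $H>0$. It is smooth and umbilic, and $R_g=-nd$ along it. The function $U$ is constant on $\Sigma'$, so Lemma~\ref{lem:spec} gives
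\[
R_{\Sigma'}=kd(d-1)\big(|N|/|\Sigma'|\big)^{2/d}.
\]
Thus a constant multiple $h'$ of the induced metric has the same volume and scalar curvature as $h$.

\emph{Step 2: a collar of $\Sigma'$.} By the Gauss equation, the scalar curvature of a normal graph over $\Sigma'$ is a second-order operator in the graph function. A normal variation $\varphi$ changes the induced metric conformally, so the linearization is
\begin{equation}\label{eq:lin}
\varphi\longmapsto-\frac{2H}d\big((d-1)\Delta_\Sigma\varphi+R_{\Sigma'}\varphi\big).
\end{equation}
Since $R_{\Sigma'}\le0$, this is invertible on functions of mean zero. By the implicit function theorem, the $C^{2,\alpha}$-small graphs of constant scalar curvature form a smooth foliation. Their areas increase strictly outward.

For each $a$ slightly larger than $P(\Omega)$, Proposition~\ref{prop:grow} gives an extremal region of perimeter $a$, obtained by moving $\Sigma'$. The moved component is not minimal, by weak convergence of $H$. So Step 1 applies to it. By Schauder estimates it is $C^{2,\alpha}$-close to $\Sigma'$, and hence it is a leaf. All nearby outer leaves arise in this way, so they all have the properties in Step 1. Formula \eqref{eq:lin}, applied on each leaf, shows that the lapse is constant on that leaf. Hence the collar is a warped product $\dd s^2+\hat r(s)^2h'$ with $\hat r'>0$. The equation $R_g=-nd$ becomes
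\begin{equation}\label{eq:ode}
2\hat r\hat r''=n\hat r^2+(n-2)(k-\hat r'^2).
\end{equation}
It has the first integral $2m'=\hat r^{n-2}(\hat r^2+k-\hat r'^2)$.

\emph{Step 3: continuation.} Let $T$ be the supremum of those $t$ with the following two properties. The normal exponential map embeds $[0,t]\times\Sigma'$ as such a warped product. Its outer leaf $\Sigma_t$ is a boundary component of an extremal region that contains $\Omega$ and the collar and has perimeter $P(\Omega)+|\Sigma_t|-|\Sigma'|$.

Suppose $T<\infty$. By Lemma~\ref{lem:adm} and Proposition~\ref{prop:ineq}, $\Sigma_T$ is an embedded boundary component of an admissible region $\Omega_T$ with $\mm(\Omega_T)=m$. If $\hat r'(T)=0$, then $\hat r''(T)<0$, by uniqueness for \eqref{eq:ode}. Then $\Sigma_T$ is an unstable minimal hypersurface, which contradicts (A1). So $H>0$ on $\Sigma_T$. We must have $D(\Omega_T^*)=D(\Omega_T)$, since otherwise $\mm(\Omega_T^*)>m$. By Lemma~\ref{lem:adm}(3), $\Sigma_T$ is therefore a component of $\partial\Omega_T^*$. Step 2 now extends the collar, a contradiction. So $T=\infty$.

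The infinite collar is open and closed in $M\setminus\Omega$, which is connected by (A1). Hence it is the whole exterior. In particular $\partial\Omega=\Sigma'$, $\hat r\to\infty$, and $m'=\mm(\Omega)=m$.

\emph{Step 4: the cross-section.} It remains to identify $(\Sigma',h')$ with $(N,h)$. The function $s$ is the distance to $\Sigma'$, so $\log r-s$ is bounded. Also $\nabla_g^2V=Vg+O(r^{1-q})$. Thus $V''=V+O(e^{(1-q)s})$ along the normal geodesics, and $e^{-s}V$ converges uniformly on $\Sigma'$. It follows that $r/\hat r$ converges uniformly to a positive continuous function $v$.

The completion of the end in the metric $r^{-2}g$ has boundary $(N,h)$ in one description and $(\Sigma',v^{-2}h')$ in the other. This gives a conformal homeomorphism from $(N,h)$ to $(\Sigma',h')$. Such a map is smooth, by \cite{LF}, or by Weyl's lemma if $d=2$. Conformal metrics with the same volume and the same constant nonpositive scalar curvature coincide. So the map is an isometry.
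\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The inequality was proved in Section~\ref{sec:large}, and a Kottler exterior of mass $m$ gives equality by direct computation. Conversely, suppose $\Gamma^*$ is extremal, and let $\Sigma'$ be an essential component of its boundary. Moving $\Sigma'$ by Proposition~\ref{prop:grow} gives extremal regions $\Omega_a\to\Gamma^*$ of every perimeter $a$ slightly larger than $P(\Gamma^*)$.

We claim that the moved component is not minimal for some sequence $a_j\downarrow P(\Gamma^*)$. This is clear if $\Sigma'$ is not minimal. If it is minimal, then it is stable, so $\ker L$ has dimension at most one. By the implicit function theorem, all nearby minimal graphs lie in one smooth one-parameter family. They are critical points of area on that family, so by Sard's theorem their areas form a null set. This proves the claim.

By Proposition~\ref{prop:rigid}, the exterior of each $\Omega_{a_j}$ is a Kottler exterior of mass $m$. So $\partial\Gamma^*=\Sigma'$. The boundaries have constant mean curvature, and hence they converge smoothly. Their normal exponential maps converge to an isometry from $([0,\infty)\times N,\dd s^2+\hat r^2h)$ onto the exterior of $\Sigma'$. Here $\hat r$ is a nondecreasing solution of \eqref{eq:ode} with $m'=m$. It is not constant, because $\Gamma^*$ is its own hull. So the exterior is a Kottler exterior of mass $m$.
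\end{proof}

\begin{proof}[Proofs of Theorem~\ref{thm:penrose} and Corollary~\ref{cor:pmt}]
By Lemma~\ref{lem:adm}, $0\le H\le H_0$ on $\Sigma$. So $2\mm(\Sigma)$ is at least the right side of \eqref{eq:penrose}, with equality exactly when $H=H_0$ almost everywhere. If $H=H_0>0$, then $\Sigma\subset\partial M$, because $\Sigma$ is minimal elsewhere. Since $M$ is connected, it is then the exterior of $\Sigma$. So Theorem~\ref{thm:penrose} follows from Theorem~\ref{thm:main}.

For $k=0$, take $H_0=n-1$. For $k=-1$ and $H_0<n-1$, the right side of \eqref{eq:penrose} has its unique minimum $-\frac2n\rho_*^{n-2}$ at $\rho=\rho_*$. If $H_0=0$, equality would make $\rho_*$ a double zero of $r^2-1-2mr^{2-n}$, which a Kottler exterior does not allow.
\end{proof}

\subsection{An application to static uniqueness}
Harvie and Wang \cite[Theorem 1.11]{HW} proved a reverse inequality for static black holes. Let $(M^3,g,V)$ be an ALH static system in their sense, with $k=-1$, mass $m\ge0$, and connected horizon satisfying $\chi(\partial M)\le\chi(N)$. They show that $2m\le\rho^3-\rho$, where $|\partial M|=|N|\rho^2$, with equality only for Kottler metrics. The horizon is minimal and outer-minimizing \cite[Section 2]{HW}. They point out that the Penrose inequality would therefore give uniqueness, and Theorem~\ref{thm:penrose} supplies it.

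\begin{corollary}
An ALH static system in the sense of \cite{HW} with $k=-1$, $m\ge0$ and $M\cong[1,\infty)\times N$ is a Kottler exterior bounded by its horizon.
\end{corollary}

\end{document}
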